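\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem*{assumption*}{Assumption}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\s}{\sigma}
\newcommand{\meas}{\operatorname{meas}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Counting zeros of linear combinations of $L$-functions]{Fluctuations of the number of zeros\\ of linear combinations of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

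\begin{document}

\begin{abstract}
We determine the limiting distribution and the moments of the error term in the zero counting formula for a linear combination of $L$-functions. We show unconditionally that Selberg's central limit theorem for $S(t)$ holds for the Davenport--Heilbronn function and for Hurwitz zeta-functions with rational parameter. For Epstein zeta-functions the limit exists, but in general it is not Gaussian.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

The fluctuations of the number of zeros of an $L$-function are governed by the primes. Let $S(t)$ be the error term in the Riemann--von Mangoldt formula for $\zeta(s)$. Selberg \cite{Se46} proved that for every positive integer $k$
\begin{equation}\label{Smom}
\frac1T\int_T^{2T}S(t)^{2k}dt\sim\frac{(2k)!}{k!(2\pi)^{2k}}(\log\log T)^k,
\end{equation}
and his work gives, for every fixed $V$,
\begin{equation}\label{SCLT}
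\lim_{T\to\infty}\frac1T\meas\Bigg\{t\in[T,2T]:\frac{S(t)}{\sqrt{\frac1{2\pi^2}\log\log T}}>V\Bigg\}=\int_V^\infty e^{-w^2/2}\frac{dw}{\sqrt{2\pi}}.
\end{equation}
Fujii \cite{Fu} and Tsang \cite{Ts} treated the number of zeros in short intervals. Selberg \cite{Se92} and Bombieri and Hejhal \cite{BH} extended \eqref{SCLT} to more general $L$-functions. All these proofs begin by taking the logarithm of an Euler product.

Several classical Dirichlet series have a zero counting formula but, in general, no Euler product. Three examples go back to Davenport and Heilbronn \cite{DH}.
\begin{itemize}
\item The Davenport--Heilbronn function $f(s)=cL(s,\chi)+\overline{c}L(s,\overline\chi)$, where $\chi$ is a complex character modulo $5$ and $c\ne0$ is chosen so that $f$ has a functional equation (see \cite[\S10.25]{Ti} and \cite{BG}).
\item The Hurwitz zeta-function $\zeta(s,\alpha)$ with rational $\alpha\in(0,1]$.
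\item The Epstein zeta-function $\zeta_Q(s)$ of a positive definite integral binary form $Q$, with discriminant $D$ and minimum $m_Q$.
\end{itemize}
For these functions $F$, the number of nontrivial zeros up to height $t$ has the respective main terms
\[
\frac t{2\pi}\log\frac{5t}{2\pi e},\qquad \frac t{2\pi}\log\frac{t}{2\pi e\alpha},\qquad \frac t\pi\log\frac{\sqrt{|D|}\,t}{2\pi e\,m_Q},
\]
and an error term $S_F(t)\ll\log t$ (see \cite{LG, St}).

The horizontal distribution of these zeros has been studied extensively. Bombieri and Hejhal \cite{BH} observed that one term of a linear combination of $L$-functions usually dominates the others. Under the Riemann Hypothesis and a spacing hypothesis for the constituents, they deduced that almost all zeros of a combination with a functional equation lie on the critical line; see \cite{La} for recent work based on this observation. Hejhal \cite{He} and Lamzouri and Lee \cite{LL} counted zeros to the right of the line. About the vertical distribution much less is known. We know of no limit law or mean square formula for $S_F(t)$ in these examples, even conditionally, apart from the cases where $F$ has an Euler product. In this paper we solve this problem. The following is a special case of our results.

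\begin{theorem}\label{ThmIntro}
\begin{enumerate}
\item[(i)] Let $F$ be the Davenport--Heilbronn function, or a Hurwitz zeta-function with rational parameter. Then \eqref{Smom} and \eqref{SCLT} hold with $S_F$ in place of $S$.
\item[(ii)] Let $F=\zeta_Q$, where $D$ is a fundamental discriminant, and let $t$ be uniform in $[T,2T]$. Then $S_F(t)/\sqrt{\frac1{2\pi^2}\log\log T}$ converges in distribution, with all moments, as $T\to\infty$. The limit is Gaussian if and only if $\Re\chi(Q)=0$ for every non-real character $\chi$ of the class group.
\item[(iii)] If in {\rm(ii)} the class number is $3$, for instance if $Q=x^2+xy+6y^2$, then
\[
\frac1T\int_T^{2T}S_F(t)^2dt\sim\frac3{4\pi^2}\log\log T,
\]
and the limit in \eqref{SCLT}, with $S_F$ in place of $S$, equals
\[
\int_0^1\bigg(\int_{V/\sqrt{1+x}}^\infty e^{-w^2/2}\frac{dw}{\sqrt{2\pi}}\bigg)\frac{dx}{\pi\sqrt{x(1-x)}}.
\]
\end{enumerate}
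\end{theorem}

\begin{remark}
Theorem \ref{ThmIntro} is unconditional. For the principal form, (ii) says that the limit is Gaussian exactly when there is one class in each genus.
\end{remark}

\begin{remark}\label{RemDH}
The arcsine law of (iii) also occurs for the Davenport--Heilbronn function. Both $S_f$ and $S_{L(\cdot,\chi)}$ are asymptotically Gaussian. However, their normalized difference converges to $\sqrt{2\mathfrak a}\,Z$, where $\mathfrak a$ has the arcsine law and $Z$ is an independent standard Gaussian.
\end{remark}

\begin{remark}
Our limit laws are functionals of Brownian motion. The Brownian behaviour of $\log\zeta(\s+it)$ as $\s\downarrow\frac12$ is due to Bourgade \cite{Bo} and Vassaux \cite{Va}, and the latter deduces an arcsine law from it. Goulden \cite{Go} recently proved a central limit theorem for the counting error of certain equations in which $\zeta(s)$ meets a moving target.
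\end{remark}

\subsection{Sketch of the proof and plan of the paper}
The error term is a variation of $\arg F$ along a horizontal line. We cut the line into about $\log\log T$ pieces, on which $\s-\frac12\asymp2^{-u}$. As in \cite{BH}, on most pieces one $L$-function dominates, and $\arg F$ moves with its argument. The dominant function changes with $u$, and there are two difficulties.

First, on a piece where no term dominates, $F$ might be extremely small and wind many times. Such logarithmic singularities are among the obstacles met in \cite{He, LL}. We show that the winding on each piece has bounded moments, uniformly down to the critical line. To do so we prove a law of large numbers for the Wronskian of the $L$-functions, which provides a nearby point where $F$ is not small, and we then apply Harnack's inequality. Wronskians are a classical tool for bounding the zeros of linear combinations; see \cite{VP}.

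Second, one expects about $\sqrt{\log\log T}$ pieces without a dominant term, which is the size of $S_F(t)$ itself. So their contributions must be shown to cancel. By the Cauchy--Riemann equations the winding on a piece is a derivative in $t$. This makes it close to a martingale difference for the dyadic filtration in $t$. Dyadic martingales were used in a similar way for Bloch functions by Makarov \cite{Ma}, and our decomposition is that of McLeish \cite{Mc}.

Section \ref{SecRes} contains the general statements. Section \ref{SecL} collects what we need about single $L$-functions. Sections \ref{SecLoc} and \ref{SecSum} deal with the two difficulties. The theorems are proved in Section \ref{SecPf}, and Section \ref{SecEnd} lists some remaining questions.

\section{\textbf{Definitions and general results}}\label{SecRes}

Let $L_1,\dots,L_r$ belong to the Selberg class \cite{Se92}. In particular, for $\s>1$ we have $\log L_j(s)=\sum_n b_j(n)n^{-s}$ with $b_j$ supported on prime powers, and
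\[
L_j(s)=\Delta_j(s)\overline{L_j(1-\overline s)},\qquad
\Delta_j(s)=\varepsilon_jQ_j^{1-2s}\prod_\ell\frac{\Gamma(\lambda_{j\ell}(1-s)+\overline{\mu_{j\ell}})}{\Gamma(\lambda_{j\ell}s+\mu_{j\ell})}.
\]
We write $a_j(p)=b_j(p)$. The following assumption is in force throughout.

\begin{assumption*}
\begin{itemize}
\item[(A1)] We have $b_j(n)\ll1$, the $\mu_{j\ell}$ are real, and all $L_j$ have the same degree $d=2\sum_\ell\lambda_{j\ell}>0$.
\item[(A2)] (Orthogonality) There are constants $n_j>0$ such that
\[
\sum_{p\le x}a_i(p)\overline{a_j(p)}\log p=\delta_{ij}n_jx+O(x/\log x).
\]
\item[(A3)] (Zero density) There is $\kappa>0$ such that, uniformly for $\s\ge\frac12$, each $L_j$ has $O(T^{1-\kappa(\s-1/2)}\log T)$ zeros $\beta+i\gamma$ with $\beta\ge\s$ and $0\le\gamma\le T$.
\end{itemize}
\end{assumption*}

\begin{remark}\label{RemDens}
Condition (A3) was proved by Selberg \cite{Se46} for $\zeta(s)$ and by Fujii \cite{Fu} for Dirichlet $L$-functions. Beckwith, Liu, Thorner and Zaharescu \cite[Theorem 1.1]{BLTZ} proved it for every cuspidal automorphic representation of $GL(2)$ over $\mathbb Q$ with unitary central character.
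\end{remark}

We call
\[
F(s)=\sum_{j=1}^rc_j(s)L_j(s)
\]
an \emph{admissible combination} if the $c_j$ are Dirichlet polynomials with $\inf_t|c_j(\frac12+it)|>0$. Nonzero complex constants are allowed. We do not require $F$ to have a functional equation.

Fix a large constant $A\ge2$, and let $N_F(T)$ count with multiplicity the zeros of $F$ with $1-A\le\beta\le A$ and $0<\gamma\le T$. Enlarging $A$ changes $N_F(T)$ by $O(1)$, and there is a constant $C_F$ such that
\begin{equation}\label{defS}
N_F(T)=\frac d{2\pi}T\log T+C_FT+S_F(T),\qquad S_F(T)\ll\log T.
\end{equation}
We recall the proof in Section \ref{SecCount}. Formula \eqref{defS} defines $S_F$.

Let $X_1,\dots,X_r,Y_1,\dots,Y_r$ be independent standard real Brownian motions. Let $J(v)$ be the least index $j$ maximizing $\sqrt{n_j}X_j(v)$, and put
\[
I=\sum_{j=1}^r\sqrt{n_j}\int_0^1\one_{\{J(v)=j\}}\,dY_j(v),\qquad \Theta=\int_0^1n_{J(v)}\,dv.
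\]
Let $Z$ be a standard Gaussian independent of everything else. Conditioning on $X$ shows that $I$ has the law of $\sqrt\Theta\,Z$. From now on $\LL=\log\log T$, the variable $t$ is uniform in $[T,2T]$, and $T\to\infty$.

\subsection{Results for the counting function}

\begin{theorem}\label{ThmMain}
Let $F$ be an admissible combination of $L_1,\dots,L_r$. Then
\[
\Big(\frac{\LL}{2\pi^2}\Big)^{-1/2}\big(S_F(t),S_{L_1}(t),\dots,S_{L_r}(t)\big)\longrightarrow\big(I,\sqrt{n_1}Y_1(1),\dots,\sqrt{n_r}Y_r(1)\big)
\]
in distribution and with all mixed moments. If $\widetilde F$ is another admissible combination of the same functions, then $\int_T^{2T}(S_F(t)-S_{\widetilde F}(t))^2dt=o(T\LL)$.
\end{theorem}

\begin{corollary}\label{CorMom}
For every positive integer $k$,
\[
\frac1T\int_T^{2T}S_F(t)^{2k}dt\sim\mathbf E[\Theta^k]\frac{(2k)!}{k!(2\pi)^{2k}}\LL^k.
\]
The limit law of $S_F$ is Gaussian if and only if $n_1=\dots=n_r$.
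\end{corollary}

\subsection{Results for short intervals}
For $0\le\theta\le1$, let $X'$ be an $r$-dimensional Brownian motion which equals $X$ on $[0,1-\theta]$ and continues independently afterwards. Define $J'$ from $X'$ in the same way as $J$, and put
\[
\Theta_\theta=\frac12\int_0^1\big(n_{J(1-\theta+\theta v)}+n_{J'(1-\theta+\theta v)}\big)dv.
\]

\begin{theorem}\label{ThmShort}
Let $F$ be an admissible combination. For every positive integer $k$, uniformly for $0<h\le1$,
\begin{equation}\label{Fujii}
\frac1T\int_T^{2T}\big(S_F(t+h)-S_F(t)\big)^{2k}dt\ll_k\big(\log(2+h\log T)\big)^k.
\end{equation}
Suppose further that $\lambda:=\log(h\log T)\to\infty$ and $\lambda/\LL\to\theta$. Then
\[
\frac{\pi}{\sqrt\lambda}\big(S_F(t+h)-S_F(t)\big)\longrightarrow\sqrt{\Theta_\theta}\,Z
\]
in distribution and with all moments.
\end{theorem}

For the functions in Theorem \ref{ThmIntro}(i) we have $\Theta_\theta=1$. So for them the Gaussian law holds as soon as the interval contains a growing number of zeros on average.

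\begin{corollary}\label{CorGap}
Let $\gamma$ run over the distinct ordinates counted by $N_F$. Let $m(\gamma)$ be the number of zeros with ordinate $\gamma$, and let $\gamma^+$ be the next ordinate. For every positive integer $k$,
\[
\sum_{T<\gamma\le2T}m(\gamma)^k\ll_kT\log T,\qquad\sum_{T<\gamma\le2T}(\gamma^+-\gamma)^k\ll_kT(\log T)^{1-k}.
\]
\end{corollary}

\section{\textbf{Mean values and limit laws for the $L$-functions}}\label{SecL}

We write $\PP$, $\EE$ and $\|\cdot\|_k$ for probability, expectation and the $L^k$ norm with respect to $t\in[T,2T]$. We use $\mathbf P$ and $\mathbf E$ for auxiliary random variables. Put
\[
U=\lfloor\LL/\log2\rfloor,\qquad\s_*=\tfrac12-2^{-U},\qquad\s_u=\s_*+2^{-u}\quad(0\le u\le U).
\]
Thus $2^U\le\log T<2^{U+1}$ and $\s_U=\frac12$. Logarithms are defined by horizontal continuation from the right, and we ignore the null set of $t$ for which this meets a zero. Implied constants may depend on the functions involved and on fixed exponents such as $k$.

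Our basic input is Selberg's approximation of $\log L_j$ by a Dirichlet polynomial (\cite[Theorem 1]{Se92}, see also \cite{Ts}). We use it in the form proved by Inoue and Li \cite{IL}.

\begin{lemma}\label{LemSel}
Let $k\ge1$ be an integer, let $0<\vartheta<1/k$ be fixed, and put $x=T^\vartheta$. There is $c>0$ such that, uniformly for $\s\ge\frac12$,
\[
\Big\|\log L_j(\s+it)-\sum_{n\le x}b_j(n)n^{-\s-it}\Big\|_{2k}\ll T^{-c(\s-1/2)}.
\]
\end{lemma}

\begin{proof}
Our assumption implies the hypotheses of \cite[Proposition 3.3]{IL}. That result bounds the $2k$-th power of the left side by a constant times
\[
T^{\delta(1-2\s)}+\Big(\sum_{x<p\le T^{1/k}}|a_j(p)|^2p^{-2\s}\Big)^k
\]
for some $\delta>0$. The sum over $p$ is $\ll x^{1-2\s}$.
\end{proof}

We also use two standard facts. If $x^k\le T$, the mean value theorem for Dirichlet polynomials gives
\begin{equation}\label{Khin}
\Big\|\sum_{p\le x}\alpha_pp^{-i\ell t}\Big\|_{2k}\ll\Big(\sum_{p\le x}|\alpha_p|^2\Big)^{1/2}\qquad(\ell=1,2).
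\end{equation}
Next, let $\mathcal X(p)$ be independent and uniform on the unit circle. Let $\Pi$ be a polynomial of bounded degree in variables indexed by $p\le x$ and in their conjugates, with coefficients of total modulus $x^{O(1)}$. Since $|\log(a/b)|\ge1/\max(a,b)$ for distinct positive integers $a,b$, we have
\begin{equation}\label{Transfer}
\EE\,\Pi\big((p^{-it})_p\big)=\mathbf E\,\Pi\big((\mathcal X(p))_p\big)+O(x^{O(1)}/T).
\end{equation}
Lemma \ref{LemSel}, \eqref{Khin} and \eqref{Transfer} also apply on $[T/2,T]$ and $[2T,4T]$. Hence all upper bounds below remain valid when $t$ is shifted by a bounded amount. We use this without further comment.

For $2^{-U}\le y\le H\le A$, put
\[
\mathcal R(y,H)=\{z:\ y/4\le\Re z-\s_*\le4H,\ |\Im z|\le4H\}.
\]

\begin{lemma}\label{LemInc}
For fixed $k\ge1$ and all $z,z'\in\mathcal R(y,H)$,
\[
\big\|\log|L_j(z+it)|-\log|L_j(z'+it)|\big\|_k\ll\sqrt{\log(2H/y)}.
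\]
\end{lemma}

\begin{proof}
If $\Re z<\frac12$, then $1-\overline z\in\mathcal R(y,H)$, and $|L_j(z+it)|\asymp|L_j(1-\overline z+it)|$ by the functional equation. So we may assume that $\Re z,\Re z'\ge\frac12$. Apply Lemma \ref{LemSel} with small $\vartheta$. Prime squares contribute $O(1)$ by \eqref{Khin}, and higher prime powers contribute $O(1)$ trivially. For the primes we use \eqref{Khin} and
\[
\sum_{p\le x}|p^{-z}-p^{-z'}|^2\ll\sum_{\log p\le1/H}\frac{(H\log p)^2}p+\sum_{1/H<\log p\le1/y}\frac1p+\sum_{\log p>1/y}\frac1{p^{1+y/2}}\ll\log\frac{2H}y.
\]
Here we used that $p^{-2\s_*}\ll1/p$ for $p\le T$.
\end{proof}

Write $\Lambda_j(u,t)=\log L_j(\s_u+it)$. The next lemma is a multi-scale form of the joint central limit theorem of \cite{BH}; compare \cite{Bo, Va}.

\begin{lemma}\label{LemCLT}
We have $\|\Lambda_j(0,t)\|_2\ll1$, and $\|\Lambda_j(b,t)-\Lambda_j(a,t)\|_2\ll\sqrt{b-a}$ for integers $0\le a<b\le U$.

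Let $(u_i,u_i']$ be a fixed number of disjoint subintervals of $(0,U]$, with integer endpoints and $u_i'-u_i\to\infty$. Put
\[
\xi_{ij}(t)=\frac{\Lambda_j(u_i',t)-\Lambda_j(u_i,t)}{\sqrt{\frac12n_j(u_i'-u_i)\log2}},
\]
and let $0<h=h(T)\le1$. Consider all the $\xi_{ij}(t)$, together with the $\xi_{ij}(t+h)$ for those $i$ which satisfy $h\ge2^{-u_i-1}$ for all large $T$. Their real and imaginary parts converge jointly to independent standard Gaussians.
\end{lemma}

\begin{proof}
Lemma \ref{LemSel} with $k=1$ and $x=T^{1/2}$, and the estimates of the previous proof, give
\[
\Big\|\Lambda_j(u,t)-\sum_{p\le x,\ \log p\le2^u}a_j(p)p^{-1/2-it}\Big\|_2\ll1.
\]
The first assertions follow from this and \eqref{Khin}.

Let $\omega=\min_i(u_i'-u_i)$. Discarding the primes with $\log p>2^U/\omega$ costs $O(\sqrt{\log\omega})$ in $L^2$, which is negligible. The remaining primes are at most $T^{o(1)}$. So by \eqref{Transfer} every fixed moment may be computed with $\mathcal X(p)$ in place of $p^{-it}$. Before normalization, the joint cumulants of order at least $3$ are then $\ll\sum_pp^{-3/2}\ll1$. By (A2) and partial summation, for $|\tau|\le1$ and $1\le v<v'$,
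\[
\sum_{v<\log p\le v'}\frac{a_i(p)\overline{a_j(p)}}{p^{1+i\tau}}=\delta_{ij}n_j\int_v^{v'}e^{-i\tau w}\frac{dw}w+O(1).
\]
The integral equals $\log(v'/v)$ if $\tau=0$, and it is $O(1)$ if $|\tau|v\ge\frac12$. This gives the required covariances, and the method of moments completes the proof.
\end{proof}

In particular, if finitely many integers $u_i\in[0,U]$ satisfy $u_i/U\to v_i$, then jointly in distribution
\begin{equation}\label{BM}
\Lambda_j(u_i,t)\big/\sqrt{\LL/2}\longrightarrow\sqrt{n_j}\big(X_j(v_i)+iY_j(v_i)\big).
\end{equation}

\section{\textbf{Local estimates for linear combinations}}\label{SecLoc}

We shall need both $F$ and its reflection in the critical line. So in this section and the next we consider
\[
G=\sum_{j=1}^rg_j,\qquad g_j=c_jL_j,
\]
under weaker conditions. We assume that, for large $t$, the $c_j$ are holomorphic and bounded in each vertical strip, and that
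\begin{equation}\label{Gcond}
|c_j(\tfrac12+it)|\gg1,\qquad|G(A+it)|\gg1.
\end{equation}
By Cauchy's estimates there is $\eta>0$ such that, for $|\s-\frac12|\le\eta$ and large $t$, we have $|c_j|\asymp1$ and each derivative of $\log c_j$ is bounded. Everything we prove about $G$ applies also to a single $L_j$, by taking $r=1$.

\subsection{A nearby point without cancellation}

\begin{lemma}\label{LemWr}
For every positive integer $K$ there is $m_0$ with the following property. Let $m\ge m_0$ and $m2^{-U}\le y\le1/m$. Outside a set of $t$ of probability $O_K(m^{-K})$, there is a point $s=\frac12+y+i(t+v)$ with $0\le v\le my$ such that no $L_j$ vanishes in $|z-s|\le y/2$ and
\begin{equation}\label{nocancel}
\max_{|z-s|\le y/4}|G(z)|\ge m^{-r}\max_j|L_j(s)|.
\end{equation}
\end{lemma}

\begin{proof}
Put $H=my\le1$, and note that $y\log T\ge m$ and $m\le\log T$. Let $\mathcal G$ be the event that no $L_j$ has a zero with $\beta\ge\frac12+\frac y4$ and $|\gamma-t|\le2H$. By (A3),
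\[
\PP(\mathcal G^c)\ll my\,T^{-\kappa y/4}\log T\ll me^{-\kappa m/8}.
\]
If $r=1$, the conclusion holds on $\mathcal G$ with $v=0$. So let $r\ge2$.

On $\mathcal G$, with $s=\frac12+y+i(t+v)$, consider the matrix
\[
\mathcal W(v)=\big(y^\nu g_j^{(\nu)}(s)/g_j(s)\big)_{0\le\nu<r,\ 1\le j\le r}.
\]
Its entries are fixed polynomials in the quantities
\[
z_{j\nu}(v)=y^\nu(\log g_j)^{(\nu)}(s)\qquad(1\le\nu<r).
\]
Hence $\det\mathcal W(v)=\mathcal D(z(v))$ for a fixed polynomial $\mathcal D$. This polynomial is not zero, because it becomes a Vandermonde determinant when the variables with $\nu\ge2$ vanish.

Let $k=4K$ and $x=T^\vartheta$, where $\vartheta$ is small in terms of $k$ and $r$. Put
\[
z^0_{j\nu}(v)=\sum_{p\le x}a_j(p)(-y\log p)^\nu p^{-s},\qquad\mathcal Q=\frac1H\int_0^H|\mathcal D(z^0(v))|^2dv.
\]
Let $k'$ be any exponent bounded in terms of $k$ and $r$. By \eqref{Khin} we have $\|z^0_{j\nu}(v)\|_{k'}\ll1$. On $\mathcal G$, the difference estimated in Lemma \ref{LemSel} is holomorphic in $|z-s|\le y/2$. So $y^\nu$ times its $\nu$-th derivative at $s$ is bounded by a constant times its mean modulus on this disc. The factor $c_j$ and the higher prime powers contribute $O(y)$ to $z_{j\nu}$ in $L^{k'}$. Therefore
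\[
\|\one_{\mathcal G}(z_{j\nu}(v)-z^0_{j\nu}(v))\|_{k'}\ll y+T^{-cy/2}\ll1/m.
\]
Let $\mathcal N(v)\ge1$ be the largest modulus of an entry of $\mathcal W(v)$. The inequalities of H\"older and Minkowski now give
\begin{equation}\label{Wapprox}
\Big\|\one_{\mathcal G}\Big(\frac1H\int_0^H|\det\mathcal W(v)|^2dv-\mathcal Q\Big)\Big\|_k\ll\frac1m,\qquad
\Big\|\frac{\one_{\mathcal G}}H\int_0^H\mathcal N(v)^{2r+2}dv\Big\|_k\ll1.
\end{equation}

We next study $\mathcal Q$ with $p^{-it}$ replaced by $\mathcal X(p)$. The joint cumulants of the $z^0_{j\nu}(v)$ and their conjugates are $O(1)$, and those of order at least $3$ are $O(y^3)$. Since $y\le1/m$ and $y\log x\ge\vartheta m$, condition (A2) gives
\[
\mathbf E\,z^0_{i\nu}(v)\overline{z^0_{j\nu'}(v)}\longrightarrow\delta_{ij}n_j\int_0^\infty(-w)^{\nu+\nu'}e^{-2w}\frac{dw}w\qquad(m\to\infty),
\]
uniformly in the other parameters. The limit matrix is positive definite, since the functions $w^\nu$ are linearly independent. So the moments of $z^0(v)$ tend to those of a nondegenerate complex Gaussian vector. The number $\mu=\mathbf E|\mathcal D(z^0(v))|^2$ does not depend on $v$, and we conclude that $\mu\gg1$ for $m\ge m_0$.

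Expand the covariance of $|\mathcal D(z^0(v))|^2$ and $|\mathcal D(z^0(v'))|^2$ in cumulants. Every term contains a cumulant involving both $v$ and $v'$. Such a cumulant is either $O(y^3)$ or of the form
\[
\sum_p\beta_pp^{\pm i(v-v')},\qquad\beta_p\ll\frac{y\log p}{p^{1+y}}.
\]
We have $\sum_p|\beta_p|\ll1$. As $H\le1$, the primes with $\log p$ in any interval of length $1/H$ contribute $O(y/H)=O(1/m)$ to this sum. Hence
\[
\frac1{H^2}\int_0^H\!\!\int_0^H\Big|\sum_p\beta_pp^{\pm i(v-v')}\Big|^2dv\,dv'\ll\sum_{p,q}\frac{|\beta_p\beta_q|}{1+H^2\log^2(p/q)}\ll\frac1m.
\]
It follows that $\mathbf E(\mathcal Q-\mu)^2\ll m^{-1/2}$.

Now $\mathcal Q-\mu$ is a polynomial of bounded degree in the $\mathcal X(p)$ and their conjugates. For such polynomials the $L^k$ norm is at most a constant times the $L^2$ norm, by hypercontractivity of the Poisson semigroup \cite{We}. Thus $\mathbf E(\mathcal Q-\mu)^k\ll m^{-k/4}$. Returning to $t$ by \eqref{Transfer}, we obtain $\|\mathcal Q-\mu\|_k\ll m^{-1/4}$.

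By this bound, \eqref{Wapprox} and Markov's inequality, outside a set of probability $O(m^{-K})$ the event $\mathcal G$ holds and
\[
\frac1H\int_0^H|\det\mathcal W(v)|^2dv\ge\frac\mu2,\qquad\frac1H\int_0^H\mathcal N(v)^{2r+2}dv\le m.
\]
Since $|\det\mathcal W|\ll\mathcal N^r$, the $v$ with $\mathcal N(v)>m$ contribute $O(1/m)$ to the first mean. So some $v$ satisfies $|\det\mathcal W(v)|^2\ge\mu/4$ and $\mathcal N(v)\le m$. The matrix $\mathcal W(v)$ sends $(g_j(s))_j$ to $(y^\nu G^{(\nu)}(s))_\nu$. Cramer's rule and Cauchy's estimates give
\[
\max_j|g_j(s)|\ll m^{r-1}\max_{|z-s|\le y/4}|G(z)|,
\]
and \eqref{nocancel} follows when $m_0$ is large.
\end{proof}

\subsection{The size of a linear combination on a disc}
Let $2^{-U}\le y\le A-\s_*$. Put $s_0=\s_*+y$ and $\ell(y,t)=\max_j\log|L_j(s_0+it)|$, and define
\[
M(y,t)=1+\sum_{\varrho\in\{y/20,\,y/2\}}\Big|\log\max_{|z-s_0|\le\varrho}|G(z+it)|-\ell(y,t)\Big|.
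\]

\begin{proposition}\label{PropM}
For every fixed $k$ we have $\|M(y,t)\|_k\ll1$, uniformly in $y$.
\end{proposition}

\begin{proof}
Write $\ell=\ell(y,t)$. For $y\le H\le A$ put
\[
\Phi_H=\frac1{y^2}\iint_{\mathcal R(y,H)}\sum_j\big|\log|L_j(z+it)|-\log|L_j(s_0+it)|\big|\,d\mathrm{Area}(z).
\]
Lemma \ref{LemInc} gives $\|\Phi_H\|_K\ll_K(H/y)^{5/2}$ for every $K$. Let
\[
\Omega_H=\{z:\ y/2\le\Re z-\s_*\le3H,\ |\Im z|\le3H\}.
\]
The sub-mean value inequality on discs of radius $y/4$ shows that
\begin{equation}\label{upper}
\log|G(z+it)|\le\ell+O(1+\Phi_H)\qquad(z\in\Omega_H).
\end{equation}
The case $H=y$ bounds both maxima in $M(y,t)$ from above. It remains to bound the positive part of
\[
E=\ell-\log\max_{|z-s_0|\le y/20}|G(z+it)|.
\]
For this it suffices to find $C$, independent of $K$, such that $\PP(E>m^C)\ll_Km^{-K}$ for all $m\ge m_0(K)$.

If $m^2y\le1$, put $H=m^2y$ and apply Lemma \ref{LemWr} with $my$ in place of $y$. Let $s$ be the point it provides, and let $z_1+it$ be a point where the maximum in \eqref{nocancel} is attained. If $m^2y>1$, put $H=A$, $z_1=A$ and $s=A+it$, and use \eqref{Gcond}. In both cases $H/y\ll m^2$. Outside a set of probability $O(m^{-K})$ we then have $\Phi_H\le m^6$ and
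\[
|G(z_1+it)|\ge m^{-r}\max_j|L_j(s)|.
\]
Moreover $z_1$ lies in the box
\[
\mathcal B=\{z:\ y\le\Re z-\s_*\le2H,\ |\Im z|\le2H\}.
\]
Also $s-it\in\Omega_H$, and each $\log|L_j|$ is harmonic on the disc of radius $y/4$ about $s$. So $\max_j\log|L_j(s)|=\ell+O(\Phi_H)$. By \eqref{upper}, for a suitable constant $C_1$ the function
\[
\psi(z)=\ell+C_1m^6-\log|G(z+it)|
\]
is nonnegative and superharmonic on $\Omega_H$, and $\psi(z_1)\ll m^6$.

For $z\in\mathcal B$, let $\psi^*(z)$ be the mean of $\psi$ on the disc with centre $z$ and radius $\frac12(\Re z-\s_*)$. This disc lies in $\Omega_H$, and $\psi^*(z)\le\psi(z)$. Suppose that $z'\in\mathcal B$ and $|z'-z|\le\varrho:=\frac14(\Re z-\s_*)$. Since $\psi\ge0$, its mean on the disc with centre $z'$ and radius $\varrho$ is at most $4\psi^*(z)$. Means of a superharmonic function decrease with the radius, and $\frac12(\Re z'-\s_*)\ge\varrho$. Hence $\psi^*(z')\le4\psi^*(z)$.

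We can join $z_1$ to $s_0$ by $O(\log m)$ such steps: go to the right edge of $\mathcal B$, then to the real axis, then to the left. Thus $\psi^*(s_0)\le m^{O(1)}$. The mean of $\psi$ on $|z-s_0|\le y/20$ is at most $100\psi^*(s_0)$, and so $E\le m^{O(1)}$. The exponents here do not depend on $K$, which completes the proof.
\end{proof}

\subsection{The variation of the argument at one scale}
Put $\s_{-1}=A$. For $0\le u\le U$ let
\[
W_u(t)=-\int_{\s_u}^{\s_{u-1}}\Im\frac{G'}G(\s+it)\,d\s.
\]
Then $W_G(t):=\sum_{u=0}^UW_u(t)$ is the variation of $\arg G$ from $A+it$ to $\frac12+it$. For $u\ge1$, the corresponding quantity for $L_j$ is
\[
V_{u,j}(t)=\Im\big(\Lambda_j(u,t)-\Lambda_j(u-1,t)\big).
\]
We say that \emph{$j$ leads by $R$ at $u$} if $\Re\Lambda_j(u,t)\ge\Re\Lambda_i(u,t)+R$ for all $i\ne j$.

\begin{proposition}\label{PropW}
Fix $k\ge2$. We have $\|W_u\|_k\ll1$ for $0\le u\le U$. For $1\le u\le U$,
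\begin{align}
\|W_u(t+h)-W_u(t)\|_k&\ll(2^u|h|)^{1/(2k)}&&(|h|\le2^{-u}),\label{Wcont}\\
\Big\|\frac1H\int_0^HW_u(t+v)\,dv\Big\|_k&\ll(2^uH)^{-1/2}&&(2^{-u}\le H\le1).\label{Wmean}
\end{align}
Moreover, for every event $B$ and every $R\ge1$,
\begin{equation}\label{Wlead}
\|\one_B(W_u-V_{u,j})\|_2\ll2^{-u}+R^{-1/4}+\PP\big(B\cap\{j\text{ does not lead by $R$ at }u\}\big)^{1/4}.
\end{equation}
\end{proposition}

\begin{proof}
Cut $[\s_u,\s_{u-1}]$ into $O(1)$ segments $\mathcal I$, each with left endpoint $s_0=\s_*+y$ and length at most $y/40$, where $y\asymp2^{-u}$. Fix such a segment, and write $M=M(y,t)$ and $\ell=\ell(y,t)$.

Let $z_0$ be a point of the disc $\mathbb D=\{|z-s_0-it|\le y/20\}$ at which $|G|$ is largest. Then $|G(z)|\le e^M|G(z_0)|$ for $|z-z_0|\le2y/5$. By Jensen's formula, $G$ has $O(M)$ zeros $\rho$ with $|\rho-z_0|\le y/5$. By Landau's lemma \cite[\S3.9, Lemma $\alpha$]{Ti}, on $\mathbb D$ we have
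\begin{equation}\label{factor}
G(z)=e^{\varphi(z)}\prod_\rho\frac{z-\rho}y,\qquad\varphi'(z)\ll\frac My,
\end{equation}
where the product is over these zeros and $\varphi$ is holomorphic.

Let $w(\tau)$ be the variation of $\arg G$ along $\mathcal I+i\tau$, where $|\tau-t|\le y/40$. Each zero contributes the signed angle which this segment subtends at $\rho$. This angle is bounded, and it has bounded total variation in $\tau$. So by \eqref{factor} both $w$ and its total variation are $O(M)$. Proposition \ref{PropM} now gives $\|W_u\|_k\ll1$ for every $k$.

For $|h|\le y/80$ we also get
\[
\int_{|\tau-t|\le y/80}|w(\tau+h)-w(\tau)|\,d\tau\ll|h|M(y,t).
\]
Averaging over $t$ gives $\|W_u(t+h)-W_u(t)\|_1\ll2^u|h|$, and for larger $h$ this bound is trivial. Then \eqref{Wcont} follows from the inequality $\|\phi\|_k^{2k}\le\|\phi\|_1\|\phi\|_{2k-1}^{2k-1}$.

Next, $\Re\varphi(z_0)\ge\log|G(z_0)|\ge\ell-M$. Hence on $\mathbb D$
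\[
\ell-O(M)+\sum_\rho\log\frac{|z-\rho|}y\le\log|G(z)|\le\ell+M,
\]
and therefore $\int_{\mathcal I}\big|\log|G(\s+it)|-\ell\big|\,d\s\ll yM$. The function $G'/G$ is locally integrable in the plane, and $-\Im(G'/G)=\partial_t\log|G|$. So
\[
\int_0^HW_u(t+v)\,dv=\int_{\s_u}^{\s_{u-1}}\log\Big|\frac{G(\s+it+iH)}{G(\s+it)}\Big|\,d\s.
\]
The contribution of $\mathcal I$ to the right side is
\[
\ll y\big(M(y,t)+M(y,t+H)+|\ell(y,t+H)-\ell(y,t)|\big).
\]
By Proposition \ref{PropM} and Lemma \ref{LemInc}, its $L^k$ norm is $\ll2^{-u}\sqrt{\log(2^{u+1}H)}$. This proves \eqref{Wmean}.

Finally, put
\[
\mathcal E_u=\sum_i\int_{\s_u}^{\s_{u-1}}\Big|\frac{L_i'}{L_i}(\s+it)\Big|\,d\s.
\]
By \eqref{factor}, the integral of $|G'/G|$ over $\mathbb D$ is $O(yM)$. Applying this to each $L_i$ and averaging over $t$, we find that $\|\mathcal E_u\|_1\ll1$. In \eqref{Wlead} we may assume that $u$ and $R$ are large. If $j$ leads by $R$ at $u$ and $\mathcal E_u\le R/2$, then $G=c_jL_j(1+O(e^{-R/2}))$ on $[\s_u,\s_{u-1}]+it$. In this case
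\[
W_u-V_{u,j}\ll2^{-u}+e^{-R/2}.
\]
On the rest of $B$ we use H\"older's inequality, with $\|W_u-V_{u,j}\|_4\ll1$ and $\PP(\mathcal E_u>R/2)\ll1/R$.
\end{proof}

\section{\textbf{Summation over the scales}}\label{SecSum}

Divide $[T,2T]$ into $\lceil T\rceil$ equal intervals and bisect each of them $n$ times. The resulting cells have length $H_n\in[2^{-n-1},2^{-n}]$. Let $\FF_n$ be the $\sigma$-algebra they generate, and let $\EE_n$ denote conditional expectation with respect to $\FF_n$.

\begin{lemma}\label{LemMart}
Fix $k\ge2$ and $j$. Let $Z_u=W_u$ for all $u$, or let $Z_u=W_u-V_{u,j}$ for all $u$. Let $0\le u_0<\dots<u_N\le U$ be integers. For $u_i<u\le u_{i+1}$, let $B_u\in\FF_{u_i}$. Then
\[
\Big\|\sum_{u_0<u\le u_N}\one_{B_u}Z_u\Big\|_k\ll N+\Big(\sum_{u_0<u\le u_N}\|\one_{B_u}Z_u\|_k\Big)^{1/2},
\]
where the implied constant does not depend on $N$.
\end{lemma}

\begin{proof}
Proposition \ref{PropW}, applied to $G$ and to $L_j$, shows that $\|Z_u\|_k\ll1$ and that $Z_u$ satisfies \eqref{Wcont} and \eqref{Wmean}. For $n\ge u$, Jensen's inequality and \eqref{Wcont} give
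\begin{equation}\label{fine}
\|Z_u-\EE_nZ_u\|_k\le2\sup_{|h|\le H_n}\|Z_u(t+h)-Z_u(t)\|_k\ll2^{-(n-u)/(2k)}.
\end{equation}
For $n<u$, put $H=(2^{-u}H_n)^{1/2}$. If $0\le v\le H$, the integral of $Z_u(t+v)-Z_u(t)$ over a cell of $\FF_n$ is a difference of two integrals of $Z_u$ over intervals of length $v$. By H\"older's inequality,
\[
\|\EE_n(Z_u(t+v)-Z_u(t))\|_k\ll(H/H_n)^{1-1/k}.
\]
Averaging over $v$ and using \eqref{Wmean}, we obtain
\begin{equation}\label{coarse}
\|\EE_nZ_u\|_k\ll(2^uH)^{-1/2}+(H/H_n)^{1/2}\ll2^{-(u-n)/4}.
\end{equation}

For $u_i<u\le u_{i+1}$ we have, in $L^k$,
\[
\one_{B_u}Z_u=\one_{B_u}\EE_{u_i}Z_u+\sum_{n>u_i}D_{n,u},\qquad D_{n,u}=(\EE_n-\EE_{n-1})(\one_{B_u}Z_u).
\]
Set $D_{n,u}=0$ for $n\le u_i$. By \eqref{coarse}, the first terms sum to $O(N)$ in $L^k$. For $n>u_i$ the factor $\one_{B_u}$ commutes with $\EE_n-\EE_{n-1}$. Hence \eqref{fine} and \eqref{coarse} give $\|D_{n,u}\|_k\ll2^{-|n-u|/(2k)}$. We also have $\|D_{n,u}\|_k\le2\|\one_{B_u}Z_u\|_k$.

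For each integer $\nu$, the sequence $(D_{u+\nu,u})_u$ consists of martingale differences. Burkholder's square function inequality \cite{Bu} and Minkowski's inequality give
\[
\Big\|\sum_uD_{u+\nu,u}\Big\|_k^2\ll\sum_u\|D_{u+\nu,u}\|_k^2\ll2^{-|\nu|/(2k)}\sum_u\|\one_{B_u}Z_u\|_k.
\]
Taking square roots and summing over $\nu$ proves the lemma.
\end{proof}

With $N=1$ and $B_u=[T,2T]$, the lemma gives, for every fixed $k$,
\begin{equation}\label{tail}
\Big\|\sum_{a<u\le U}W_u\Big\|_k\ll\sqrt{U-a}\quad(0\le a\le U),\qquad\|W_G\|_k\ll\sqrt\LL.
\end{equation}

Now let $a=a(T)\ge0$ be an integer with $U-a\to\infty$ and $a/U\to\alpha\in[0,1]$. Fix $N$, and put
\[
u_i=a+\lfloor i(U-a)/N\rfloor,\qquad\alpha(v)=\alpha+(1-\alpha)v.
\]
Let $j_0=1$. For $1\le i<N$, let $j_i=j_i(t)$ be the least index maximizing $\EE_{u_i}\Re\Lambda_j(u_i,t)$. Define
\[
\Sigma_N(t)=\sum_{i=0}^{N-1}\Im\big(\Lambda_{j_i}(u_{i+1},t)-\Lambda_{j_i}(u_i,t)\big).
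\]
Note that $\Sigma_N$ does not depend on the coefficients $c_j$.

By Lemma \ref{LemInc} and the first inequality in \eqref{fine},
\begin{equation}\label{condexp}
\|\EE_{u_i}\Re\Lambda_j(u_i,t)-\Re\Lambda_j(u_i,t)\|_2\ll1.
\end{equation}
At a fixed positive time, the maximum defining $J$ is almost surely attained only once. Hence for $i\ge1$ the index $j_i$ converges to $J(\alpha(i/N))$, jointly with the limits in Lemma \ref{LemCLT} and \eqref{BM}.

\begin{proposition}\label{PropApp}
We have
\[
\lim_{N\to\infty}\limsup_{T\to\infty}\frac1{\sqrt{U-a}}\Big\|\sum_{a<u\le U}W_u-\Sigma_N\Big\|_2=0.
\]
\end{proposition}

\begin{proof}
For $u_i<u\le u_{i+1}$ put $B_{u,j}=\{j_i=j\}\in\FF_{u_i}$. The difference in question is
\[
\sum_j\sum_{a<u\le U}\one_{B_{u,j}}(W_u-V_{u,j}).
\]
For $0<v\le1$, put $u=a+\lceil v(U-a)\rceil$, and let $i$ satisfy $u_i<u\le u_{i+1}$. Let $p_T(v)$ be the probability that $j_i$ does not lead by $R$ at $u$. By Lemma \ref{LemMart} and \eqref{Wlead},
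\[
\frac1{U-a}\Big\|\sum_{a<u\le U}W_u-\Sigma_N\Big\|_2^2\ll\frac{N^2}{U-a}+R^{-1/4}+\int_0^1p_T(v)^{1/4}dv.
\]
Fix $R$, and fix $v\in(i/N,(i+1)/N)$ with $i\ge1$. By \eqref{BM} and \eqref{condexp},
\[
p_T(v)\longrightarrow\mathbf P\big(J(\alpha(v))\ne J(\alpha(i/N))\big).
\]
Let $T\to\infty$ and then $R\to\infty$. By bounded convergence, the upper limit of the left side above is
\[
\ll\frac1N+\int_0^1\mathbf P\big(J(\alpha(v))\ne J(\alpha(\lfloor Nv\rfloor/N))\big)^{1/4}dv.
\]
For each $v>0$, the function $J$ is almost surely constant near $\alpha(v)$. So the last expression tends to $0$ as $N\to\infty$.
\end{proof}

\section{\textbf{Proofs of Theorems \ref{ThmIntro}, \ref{ThmMain} and \ref{ThmShort}}}\label{SecPf}

\subsection{The counting formula}\label{SecCount}
By (A1) and Stirling's formula there are $|\omega_j|=1$ and $q_j>0$ such that, for bounded $\s$ and large $t$,
\begin{equation}\label{Stirling}
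\Delta_j(\s+it)=\omega_j(q_jt^d)^{1/2-\s-it}e^{idt}\big(1+O(1/t)\big).
\end{equation}
For an admissible combination $F$, put
\[
F^*(s)=\overline{F(1-\overline s)/\Delta_1(1-\overline s)}.
\]
Then $F^*=\sum_jc_j^*L_j$, where the $c_j^*$ are holomorphic for large $t$ and
\[
c_j^*(s)=e_j(s)\big(1+O(1/t)\big),\qquad e_j(s)=\frac{\omega_1}{\omega_j}\Big(\frac{q_j}{q_1}\Big)^{s-1/2}\,\overline{c_j(1-\overline s)}.
\]

On the critical line we have $|c_j|\asymp1$ and $|e_j|\asymp1$. By \eqref{BM}, at most points of this line one of the $|L_j|$ is far larger than the others. Hence neither $\sum c_jL_j$ nor $\sum e_jL_j$ vanishes identically. Each is a general Dirichlet series, absolutely convergent for $\s>1$, whose first nonzero term dominates for large $\s$. So there are real $b,b^*$ and nonzero $C,C^*$ such that, for every large fixed $A$ and all large $t$,
\[
\Big|\frac{F(s)}{Ce^{-bs}}-1\Big|\le\frac12,\qquad\Big|\frac{F^*(s)}{C^*e^{-b^*s}}-1\Big|\le\frac12\qquad(s=A+it).
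\]
This is locally uniform in $A$, so enlarging $A$ changes $N_F(T)$ by $O(1)$. It also shows that $F$ and $F^*$ satisfy the conditions of Section \ref{SecLoc}.

Apply the argument principle to $[1-A,A]\times[t_0,t]$, with $t_0$ a large constant. On the left half use
\[
F(\s+i\tau)=\Delta_1(\s+i\tau)\overline{F^*(1-\s+i\tau)}.
\]
By \eqref{Stirling}, the two vertical sides contribute $dt\log t+(\log q_1-d-b-b^*)t+O(1)$. The top side contributes $W_F(t)+W_{F^*}(t)+O(1)$. Thus, with $2\pi C_F=\log q_1-d-b-b^*$,
\begin{equation}\label{SW}
S_F(t)=\frac1{2\pi}\big(W_F(t)+W_{F^*}(t)\big)+O(1).
\end{equation}
Both $F$ and $F^*$ grow polynomially in vertical strips. So the usual application of Jensen's formula \cite[\S9.4]{Ti} gives $S_F(t)\ll\log t$, and \eqref{defS} follows.

\subsection{The limit laws}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Apply Proposition \ref{PropApp} with $a=0$ to $F$ and to $F^*$. Since $\|W_0\|_2\ll1$, formula \eqref{SW} gives
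\begin{equation}\label{SSigma}
\lim_{N\to\infty}\limsup_{T\to\infty}\LL^{-1/2}\|\pi S_F-\Sigma_N\|_2=0.
\end{equation}
The same holds for $\widetilde F$ with the same $\Sigma_N$, which proves the last assertion of the theorem.

For fixed $N$, it follows from \eqref{BM} and \eqref{condexp} that $\Sigma_N/\sqrt{\LL/2}$ converges in distribution to
\[
I_N=\sum_j\sqrt{n_j}\int_0^1\one_{\{J(\lfloor Nv\rfloor/N)=j\}}\,dY_j(v).
\]
We have $\pi S_{L_j}(t)=\Im\Lambda_j(U,t)+O(1)$. So this convergence holds jointly with that of $\pi S_{L_j}(t)/\sqrt{\LL/2}$ to $\sqrt{n_j}Y_j(1)$. Moreover,
\[
\mathbf E(I-I_N)^2\ll\int_0^1\mathbf P\big(J(v)\ne J(\lfloor Nv\rfloor/N)\big)dv\longrightarrow0\qquad(N\to\infty).
\]
Together with \eqref{SSigma}, this proves convergence in distribution. By \eqref{tail} and \eqref{SW} the normalized vector is bounded in every $L^k$, so the mixed moments converge as well.
\end{proof}

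\begin{proof}[Proof of Corollary \ref{CorMom}]
The asymptotic formula follows from $\mathbf E[I^{2k}]=\frac{(2k)!}{2^kk!}\mathbf E[\Theta^k]$. If the $n_j$ are equal, then $\Theta$ is constant and $I$ is Gaussian.

For each $j$ and each $\varepsilon\in(0,1)$, the event that $J=j$ throughout $[\varepsilon,1]$ has positive probability. So every $n_j$ lies in the support of $\Theta$. If the $n_j$ are not all equal, it follows that
\[
\mathbf E[I^4]=3\mathbf E[\Theta^2]>3(\mathbf E\,\Theta)^2=3(\mathbf E[I^2])^2,
\]
and $I$ is not Gaussian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmShort}]
Let $a$ be the largest integer in $[0,U]$ with $h\le2^{-a}$. By \eqref{Wcont} and $\|W_0\|_k\ll1$,
\[
\Big\|\sum_{0\le u\le a}\big(W_u(t+h)-W_u(t)\big)\Big\|_k\ll1.
\]
Since $U-a\ll\log(2+h\log T)$, the bound \eqref{Fujii} follows from \eqref{tail} and \eqref{SW}.

Now let $\lambda\to\infty$ and $\lambda/\LL\to\theta$. Then $2^{-a-1}<h\le2^{-a}$ and $(U-a)\log2=\lambda+O(1)$, so $\alpha=1-\theta$. By Proposition \ref{PropApp}, we may replace $\pi(S_F(t+h)-S_F(t))$ by $\Sigma_N(t+h)-\Sigma_N(t)$, provided we let $N\to\infty$ at the end. The $t>2T-h$ may be ignored.

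By Lemma \ref{LemInc}, $\Re\Lambda_j(a,t+h)-\Re\Lambda_j(a,t)$ is bounded in $L^2$. By Lemma \ref{LemCLT}, the normalized increments over the blocks $(u_i,u_{i+1}]$, at $t$ and at $t+h$, are asymptotically independent. When $\alpha>0$ they are also asymptotically independent of the increment over $(0,a]$.

Hence for $i\ge1$ the pair $(j_i(t),j_i(t+h))$ converges to $(J(\alpha(i/N)),J'(\alpha(i/N)))$. The imaginary parts of the normalized increments converge to Gaussians independent of these indices. So $(\Sigma_N(t+h)-\Sigma_N(t))/\sqrt\lambda$ converges in distribution to $Z$ times the square root of
\[
\frac{n_1}N+\frac1{2N}\sum_{i=1}^{N-1}\big(n_{J(\alpha(i/N))}+n_{J'(\alpha(i/N))}\big).
\]
This tends to $\Theta_\theta$ in probability as $N\to\infty$. Convergence of the moments follows from \eqref{Fujii}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorGap}]
With $h=1/\log T$, formulas \eqref{defS} and \eqref{Fujii} give
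\[
h\sum_{T<\gamma\le2T}m(\gamma)^k\le\int_{T-1}^{2T}\big(N_F(t+h)-N_F(t)\big)^kdt\ll T.
\]
For the second sum, note that the gaps are bounded, by \eqref{defS}. Let $h=w/\log T$, where $w_0\le w\le\log T$ and $w_0$ is a large constant. If $\gamma^+-\gamma\ge2h$, then $|S_F(t+h)-S_F(t)|\gg w$ on at least half of $(\gamma,\gamma^+)$. By \eqref{Fujii}, such gaps have total length $\ll Tw^{-2k}(\log w)^k$. The bound follows on summing over dyadic $w$.
\end{proof}

\subsection{The examples}

\begin{proof}[Proof of Theorem \ref{ThmIntro} and Remark \ref{RemDH}]
The $L$-functions of distinct primitive Dirichlet characters satisfy (A1)--(A3) with $d=1$ and $n_j=1$. This follows from the prime number theorem in arithmetic progressions and Remark \ref{RemDens}. Thus $f$ is an admissible combination. For $(a,q)=1$ and $1\le a\le q$,
\[
q^{-s}\zeta(s,a/q)=\frac1{\varphi(q)}\sum_{\chi\bmod q}\overline\chi(a)\prod_{p\mid q}\big(1-\chi^*(p)p^{-s}\big)L(s,\chi^*),
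\]
where $\chi^*$ is the primitive character inducing $\chi$. This is admissible too. In both cases $\Theta=1$, and (i) follows.

For $f$, Theorem \ref{ThmMain} shows that the normalized difference $S_f-S_{L(\cdot,\chi)}$ converges to $\int_0^1\one_{\{J=2\}}d(Y_2-Y_1)$. By L\'evy's theorem, the time in $[0,1]$ during which the Brownian motion $X_2-X_1$ is positive has the arcsine law. This proves Remark \ref{RemDH}.

Let $D$ be fundamental. Let $h_D$ be the class number of $\mathbb Q(\sqrt D)$, and let $w_D$ be its number of units. Then
\[
\zeta_Q(s)=\frac{w_D}{h_D}\sum_\chi\overline\chi(Q)L(s,\chi),
\]
where $\chi$ runs over the class group characters. We have $L(s,\chi)=L(s,\overline\chi)$. So we combine conjugate characters, and we omit the pairs with $\Re\chi(Q)=0$.

For real $\chi$, the function $L(s,\chi)$ is a product of two Dirichlet $L$-functions. Otherwise it is the $L$-function of a cuspidal newform of weight one. Hence (A1) and (A3) hold with $d=2$. The coefficient $a_\chi(p)$ vanishes at inert primes, and at split primes
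\[
a_\chi(p)\overline{a_\psi(p)}=\sum_{\mathfrak p\mid p}\big(\chi\psi(\mathfrak p)+\chi\overline\psi(\mathfrak p)\big).
\]
The prime ideal theorem for ideal classes gives (A2), with $n_\chi=2$ for real $\chi$ and $n_\chi=1$ otherwise. The trivial character always occurs. So (ii) follows from Theorem \ref{ThmMain} and Corollary \ref{CorMom}.

If $h_D=3$, then $\Re\chi(Q)\in\{1,-\frac12\}$. Thus $r=2$ and $(n_1,n_2)=(2,1)$. So $\Theta=1+\mathfrak a$, where $\mathfrak a$ is the time in $[0,1]$ during which $\sqrt2X_1-X_2$ is positive. This time has the arcsine law and mean $\frac12$, which proves (iii).
\end{proof}

\section{\textbf{Concluding remarks}}\label{SecEnd}

\subsection{The hypotheses}
Condition (A3) is not known for cuspidal $L$-functions of degree three or more, so for them our results are conditional. We also used that the coefficients $c_j$ stay away from zero on the critical line. For non-fundamental discriminants the Euler factors at the conductor can vanish there, and we have not treated this case.

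\subsection{Dependence on the coefficients}
By Theorem \ref{ThmMain}, two combinations of the same $L$-functions have the same error term to leading order. For $r\ge2$, counting the scales at which no term dominates suggests that $S_F-S_{\widetilde F}$ is in general of size $(\log\log T)^{1/4}$, with a limit law involving Brownian local time. We have not proved this.

\end{document}
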